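\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FL}{\mathcal{F}L}
\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Cc}{\mathcal{C}^\infty_0}
\newcommand{\f}{\varphi}
\newcommand{\bk}{\mathbf{k}}

\begin{document}

\begin{abstract}
We consider Ditkin's condition in the algebra $\FL^1(\R^d)$ for sets
with a curved boundary. Polyhedra satisfy it, by a theorem of
Calder\'on, while for general convex bodies only the weaker property
of spectral synthesis is classical. We prove that the closed Euclidean
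ball is not a Ditkin set when $d\geq4$. In these dimensions the same
is true of the closure and of the complement of every bounded $C^2$
domain; a piece of boundary with three non-zero principal curvatures
is enough. The cases $d=2,3$ are left open. The proof combines the
dyadic rescaling of a non-linear change of variables with a Nikodym
arrangement of Gabor atoms.
\end{abstract}

\title[Ditkin's condition for curved domains]{Failure of Ditkin's
condition for the ball and other curved domains in $\R^d$, $d\geq4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $\FL^1(\R^d)$ be the algebra of functions with integrable Fourier
transform, normed by $\|f\|_{\FL^1}=\|\hat f\|_{L^1}$. For a closed
set $E\subset\R^d$, let $I(E)$ be the ideal of functions which vanish
on $E$, and let $I_0(E)$ be the ideal of functions with compact
support disjoint from $E$. One calls $E$ a \emph{set of synthesis} if
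$I_0(E)$ is dense in $I(E)$. It is a \emph{Ditkin set} (or Calder\'on
set) if the approximation can be done by multiplication, that is, if
\[
\inf_{g\in I_0(E)}\|f-fg\|_{\FL^1}=0,\qquad\forall f\in I(E).
\]
Half-spaces, and more generally polyhedral sets, are Ditkin sets
(\cite{calderon}, see also \cite[Chapter 7]{rudin} and \cite{warner}).
A smooth domain is locally the image of a half-space under a change of
variables, but nothing follows from this. By the Beurling--Helson
theorem \cite{bh}, non-linear changes of variables do not act on
$\FL^1$, and Cordero, Nicola and Rodino \cite{cnr} showed that in
general they lose $d/2$ derivatives.

Here we ask whether Ditkin's condition survives when the boundary is
bent. The basic example is the closed unit ball. It is a set of
synthesis in every dimension: if $f$ vanishes on it, the dilates
$f(\lambda\,\cdot)$, $\lambda<1$, vanish on larger balls and tend to
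$f$ as $\lambda\to1$. However, these dilates are not multiples of $f$.
The ball is thus one of the simplest test cases for the classical
question of how the two notions are related (see
\cite{rudin,atzmon,lt}). The work of Schwartz \cite{schwartz}, Herz
\cite{herz} and Domar \cite{domar} on spheres and hypersurfaces
concerns synthesis, and we know of no published result which decides
Ditkin's condition for the ball in any dimension $d\geq2$.

Our hypothesis on $E$ is local. We suppose that in suitable affine
coordinates $z=(x,y)\in\R^{d-1}\times\R$ there are an open ball
$V\subset\R^{d-1}$, a real function $\f\in C^2(V)$ and a number
$r_0>0$ such that
\begin{equation}\label{graph}
(x,\f(x))\in E,\qquad (x,\f(x)+s)\notin E,\qquad
\forall x\in V,\ 0<s<r_0.
\end{equation}
Nothing is assumed below the graph; in the cases of interest that side
is filled by $E$.

\begin{theorem}\label{main}
Let $E\subset\R^d$ be a closed set satisfying \eqref{graph}, and assume
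that the Hessian of $\f$ has rank at least $3$ at some point of $V$.
Then there is a function $f$ in the closure of $I_0(E)$ such that
\[
\|f-fg\|_{\FL^1}\geq1,\qquad\forall g\in I_0(E).
\]
In particular, $E$ is not a Ditkin set.
\end{theorem}

\begin{corollary}\label{ball}
Let $d\geq4$ and let $O\subset\R^d$ be a non-empty bounded open set
with $C^2$ boundary. Then neither $\overline O$ nor $\R^d\setminus O$
is a Ditkin set. In particular, the closed Euclidean ball is not a
Ditkin set.
\end{corollary}

As an illustration, take $E=\{|z|\geq1\}$, $d\geq4$. On the Fourier
side we obtain a function $F\in L^1(\R^d)$, with spectrum in the closed
unit ball, such that
\[
\|F-F\ast u\|_{L^1}\geq1
\]
for every $u\in L^1(\R^d)$ with spectrum in the open unit ball. No
summation method whose symbols are supported inside the ball recovers
$F$, even if the method is designed for this one function. For the
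cube, Calder\'on's theorem says that such a method always exists.

The analytic core of the proof is an estimate for multipliers, which
holds in every dimension $d=n+1\geq2$. Let $V\subset\R^n$ be an open
ball, let $\f$ be of class $C^2$ near $\overline V$, and assume that
\begin{equation}\label{nondeg}
\det\f''\neq0\ \text{ on }\overline V,\qquad
\nabla\f\ \text{ is injective on }V.
\end{equation}
Set
\begin{equation}\label{omega}
\Omega=\{(x,y):\ x\in V,\ 0<y-\f(x)<r_0\},
\end{equation}
and let $\cM(\Omega)$ be the set of continuous functions $m$ on
$\Omega$ such that
\begin{equation}\label{mult}
\|mh\|_{\FL^1}\leq\|h\|_{\FL^1},\qquad\forall h\in\Cc(\Omega).
\end{equation}
Given $\theta\in\Cc(V)$ and $\rho\in\Cc((1,2))$, we consider the means
of $m$ at distance about $2^{-k}$ from the graph,
\[
L_k(m)=\iint m(x,\f(x)+2^{-k}s)\,\theta(x)\rho(s)\,dx\,ds.
\]

\begin{theorem}\label{means}
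Let $n\geq1$ and $0<\alpha<n/2$, and assume \eqref{nondeg}. There is an
integer $N$ with the following property. If $\int s^j\rho(s)\,ds=0$
for $1\leq j<N$, then there are $C$ and $k_0$ such that
\begin{equation}\label{meansest}
|L_k(m)-L_{k+1}(m)|\leq Ck^{-\alpha},\qquad
\forall m\in\cM(\Omega),\ k\geq k_0.
\end{equation}
\end{theorem}

For $n\geq3$ the right-hand side of \eqref{meansest} can be taken
summable. Every multiplier then has a mean boundary value, and the
convergence is uniform on $\cM(\Omega)$. This is where the three
curvatures are used.\par
We now describe the plan of the proofs. The method for treating the
curved boundary resembles that of \cite{cnr}. There a Fourier integral
operator is cut into dyadic pieces, and the $k$-th piece is conjugated
with a dilation of ratio $2^{k/2}$. After this the second derivatives
of the phase are under control, and the operator essentially moves
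Gabor atoms along its canonical transformation. We apply a similar
rescaling to the straightening map $(x,y)\mapsto(x,y-\f(x))$, on the shell
where $y-\f(x)\asymp2^{-k}$. It turns $L_k(m)-L_{k+1}(m)$ into an
average of Gabor coefficients of $m$. The Fourier transform of each
atom is concentrated on a tube, directed along a normal to the graph,
and a modulation lets us translate this tube as we please.\par
In \cite{cnr} the atoms are summed by Schur's test. Here we add them
with random signs, after placing the tubes so that their central
portions are disjoint while the remaining portions overlap about $k^n$
times. The moment conditions on $\rho$ make the Fourier transforms of
the atoms small on the central portions, whereas after multiplication
by $m$ the coefficients to be estimated appear precisely there. This
gives a gain of almost $k^{-n/2}$.\par
By duality, Theorem \ref{means} produces a series $\sum h_jU_j$, with
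$h_j\in I_0(E)$ and $\sum\|h_j\|_{\FL^1}\|U_j\|_{\FL^\infty}<\infty$,
whose partial sums carry a unit mass to the boundary. Ditkin's
condition concerns one function at a time, so the $h_j$ have still to
be merged. We do this by constructing functions $q_j$ and distributions
$W_j$, $\mu$ for which, formally, $q_iW_j=\delta_{ij}\mu$. Then
\[
\Big(\sum_ih_iq_i\Big)\Big(\sum_jU_jW_j\Big)=\mu\sum_jh_jU_j
\]
is non-zero and supported in $E$, and $f$ is essentially the first
factor. As in \cite{cnr}, the $\FL^\infty$ estimates for the sum rest
on the separation of frequencies.\par
Several ideas are borrowed. The use of random signs on compressed
tubes is due to Fefferman \cite{fefferman}. De la Salle \cite{dls} has
recently used Kakeya sets to obtain regularity estimates for radial
$L^p$ multipliers, and the principle that an approximation property
fails when all multipliers converge at a uniform rate is that of
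Lafforgue and de la Salle \cite{ldls}. The additional difficulty here
is that the functions $h$ in \eqref{mult} live on one side of the
boundary, so that $\hat h$ cannot be confined to the tubes. Our tubes
are a two-sided variant of the digit construction of Keich
\cite{keich}. Finally, $W_j$ plays the role of the radial derivative in
Schwartz's example \cite{schwartz}, and its realization by lacunary
products is in the spirit of Malliavin \cite{malliavin}.
\par\medskip
Section \ref{sec2} collects what we need on $\FL^1$ and $\FL^\infty$.
Section \ref{sec3} contains two finite constructions. Theorem
\ref{means} is proved in Section \ref{sec4}, and Theorem \ref{main} and
Corollary \ref{ball} in Section \ref{sec5}. Section \ref{sec6}
discusses the role of the hypotheses and the remaining dimensions.

\medskip
\textbf{Notation.} We set $\hat f(\xi)=\int f(z)e^{-2\pi iz\xi}\,dz$,
$\|f\|_{\FL^p}=\|\hat f\|_{L^p}$ and
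$\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The bracket $\langle T,v\rangle$
is the bilinear extension of $\int Tv$, and $|\cdot|_\infty$ is the
maximum norm on $\R^n$. For a smooth function $\nu$ on the torus
$\T^M=\R^M/\Z^M$, the $\ell^p$ norm of its Fourier coefficients is
$\|\nu\|_{\Fl^p}$. We write $A\lesssim B$ if $A\leq CB$ with a constant
independent of the parameters that are being varied.

\section{Function spaces and preliminaries}\label{sec2}
\subsection{The spaces $\FL^1$ and $\FL^\infty$}
The Banach algebra $\FL^1$ is separable, and its dual is $\FL^\infty$.
We have $\|f\|_{L^\infty}\leq\|f\|_{\FL^1}$. Modulations and invertible
affine changes of variables are isometries of $\FL^1$, and restriction
to an affine subspace does not increase the norm.

\subsection{Multipliers and factorization}
Let $\Omega\subset\R^d$ be any bounded open set, and define
$\cM(\Omega)$ by \eqref{mult}. For each $z\in\Omega$ there is
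$h\in\Cc(\Omega)$ with $h(z)=\|h\|_{\FL^1}=1$, namely a translate of
$u\ast u$ with $u$ real, even, of small support and of unit $L^2$ norm.
Hence
\begin{equation}\label{sup}
|m|\leq1,\qquad\forall m\in\cM(\Omega).
\end{equation}

\begin{lemma}\label{duality}
Let $D\in\Cc(\Omega)$ and $c>0$, and suppose that $|\int mD|\leq c$ for
every $m\in\cM(\Omega)$. Then $D$ is a finite sum $\sum h_jU_j$, where
$h_j\in\Cc(\Omega)$, $\hat U_j\in\Cc(\R^d)$ and
\[
\sum\|h_j\|_{\FL^1}\|U_j\|_{\FL^\infty}\leq2c.
\]
\end{lemma}
\begin{proof}
For $u\in\Cc(\Omega)$, let $\|u\|_*$ be the infimum of
$\sum\|h_j\|_{\FL^1}\|U_j\|_{\FL^\infty}$ over all finite
representations $u=\sum h_jU_j$ of this kind. Choose $U$ with
$\hat U\in\Cc(\R^d)$ and without zeros on $\overline\Omega$. Writing
$u=(u/U)U$, we see that $\|\cdot\|_*$ is a finite seminorm and that
$\|u\|_*\lesssim\|u\|_{\FL^1}$. By the Hahn--Banach theorem there is a
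distribution $m$ on $\Omega$ with $\langle m,D\rangle=\|D\|_*$ and
$|\langle m,u\rangle|\leq\|u\|_*$ for all $u$. For $h\in\Cc(\Omega)$
the distribution $mh$ has compact support, and
\[
\Big|\int\widehat{mh}(-\xi)\hat U(\xi)\,d\xi\Big|
=|\langle m,hU\rangle|\leq\|h\|_{\FL^1}\|\hat U\|_{L^\infty},
\qquad\forall\,\hat U\in\Cc(\R^d).
\]
Thus $\|mh\|_{\FL^1}\leq\|h\|_{\FL^1}$. In particular $m$ is
continuous, so $m\in\cM(\Omega)$ and $\|D\|_*\leq c$.
\end{proof}

\subsection{Dilations of periodic functions}
For $\nu\in\mathcal C^\infty(\T^M)$ and $\lambda>0$ we define a function
on $\R^d$, which depends on the first coordinate only, by
\[
\nu^{[\lambda]}(z)=\nu(\lambda z_1,\lambda^2z_1,\dots,\lambda^Mz_1).
\]
Expanding $\nu$ in Fourier series, we get
\begin{equation}\label{crude}
\|u\,\nu^{[\lambda]}\|_{\FL^p}\leq\|\nu\|_{\Fl^1}\|u\|_{\FL^p},
\qquad p=1,\infty.
\end{equation}
For large $\lambda$ much more is true.

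\begin{lemma}\label{separation}
If $u\in L^1(\R^d)$ and $\nu\in\mathcal C^\infty(\T^M)$, then
\[
\limsup_{\lambda\to\infty}\|u\,\nu^{[\lambda]}\|_{\FL^\infty}
\leq\|\nu\|_{\Fl^\infty}\|u\|_{\FL^\infty},\qquad
\lim_{\lambda\to\infty}\int u\,\nu^{[\lambda]}=\hat\nu(0)\int u.
\]
\end{lemma}
\begin{proof}
By \eqref{crude} we may assume that $\nu$ is a trigonometric
polynomial. The Fourier transform of $u\,\nu^{[\lambda]}$ is then the
finite sum
\[
\sum_{\bk}\hat\nu(\bk)\,\hat u(\xi-\xi_{\bk}),\qquad
\xi_{\bk}=(\bk_1\lambda+\dots+\bk_M\lambda^M,0,\dots,0).
\]
The mutual distances of the points $\xi_{\bk}$ tend to infinity with
$\lambda$, and $\hat u$ vanishes at infinity. Hence, uniformly in
$\xi$, all terms but at most one are $o(1)$. At $\xi=0$ all terms with
$\bk\neq0$ are $o(1)$.
\end{proof}

\section{Preliminary constructions}\label{sec3}
\subsection{A Nikodym family of lines}
Let $K\geq4$ be an integer and let $0<\gamma\leq1$. Denote by $\cW$ the
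set of the $2^{nK}$ words $\omega=(\omega_1,\dots,\omega_K)$ with
$\omega_i\in\{0,1\}^n$. For $\omega\in\cW$ and $\tau\in\R$ put
\begin{equation}\label{lines}
P_\omega(\tau)=\sum_{i=1}^K2^{K-i}c_i(\tau)\,\omega_i,\qquad
c_i(\tau)=2\gamma+\tau\Big(1-\frac{2i}{K}\Big).
\end{equation}
Thus $P_\omega(\tau)=b_\omega+\tau v_\omega$ with
$b_\omega,v_\omega\in\R^n$ and $|v_\omega|_\infty\leq2^K$.

\begin{lemma}\label{nikodym}
{\rm (i)} If $0\leq\tau\leq\gamma$ and $\omega\neq\omega'$, then
$|P_\omega(\tau)-P_{\omega'}(\tau)|_\infty\geq\gamma$.\\
{\rm (ii)} If $\phi\in\mathcal S(\R^n)$ and $|\tau|\geq4\gamma$, then
\[
\int_{\R^n}\Big(\sum_{\omega\in\cW}
|\phi(\Xi-P_\omega(\tau))|^2\Big)^{1/2}d\Xi
\leq C\,2^{nK}K^{-n/2}\langle\tau\rangle^{n/2},
\]
where $C$ depends only on $n$ and $\phi$.
\end{lemma}
\begin{proof}
(i) For these $\tau$ we have $c_1\geq\dots\geq c_K\geq\gamma$. Consider
a coordinate in which the two words differ, and let $i$ be the first
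place at which they do. In this coordinate the difference has modulus
at least
\[
2^{K-i}c_i-\sum_{j>i}2^{K-j}c_j\geq c_i\geq\gamma.
\]

(ii) Put $i^*=K(1/2+\gamma/\tau)\in[K/4,3K/4]$ and
$i=\lceil i^*\rceil$. Since $c_j(\tau)=2\tau(i^*-j)/K$, we have
\[
\sum_{j>i}2^{K-j}|c_j(\tau)|\leq\frac{2|\tau|}{K}\,2^{K-i}
\sum_{l\geq1}(l+1)2^{-l}=\frac{6|\tau|}{K}\,2^{K-i}.
\]
Let $R=1+6|\tau|2^{K-i}/K$. Divide $\cW$ into $2^{ni}$ classes
according to the first $i$ letters. The $2^{n(K-i)}$ points
$P_\omega(\tau)$ of one class lie within $|\cdot|_\infty$-distance $R$
of a common point $P$. The weight $w(\Xi)=\langle(\Xi-P)/R\rangle^{n+1}$
satisfies $\int w^{-1}\lesssim R^n$, and
$w(\Xi)\lesssim\langle\Xi-P_\omega(\tau)\rangle^{n+1}$ for $\omega$ in
the class. By the Cauchy--Schwarz inequality,
\[
\int\Big(\sum_{\omega\text{ in the class}}
|\phi(\Xi-P_\omega(\tau))|^2\Big)^{1/2}d\Xi
\lesssim R^{n/2}\,2^{n(K-i)/2}.
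\]
Summing over the classes gives the bound $2^{nK}(2^{i-K}R)^{n/2}$.
Finally,
\[
2^{i-K}R\leq2^{1-K/4}+6|\tau|/K\lesssim\langle\tau\rangle/K.\qedhere
\]
\end{proof}

\subsection{Three level sets on a torus}
The next lemma provides three densities, carried by different level
sets of one function, whose second difference is small.

\begin{lemma}\label{levels}
There is an absolute constant $C_0$ with the following property. For
every $M\geq2$ there are $Q,\nu_0,\nu_1,\nu_2\in\mathcal C^\infty(\T^M)$
such that the $\nu_r$ are probability densities,
\begin{equation}\label{eigen}
Q\nu_r=r\nu_r,\qquad r=0,1,2,
\end{equation}
and, with $\Delta=\nu_0-2\nu_1+\nu_2$,
\[
\|Q\|_{\Fl^1}\leq C_0M,\qquad\|\Delta\|_{\Fl^\infty}\leq C_0M^{-2}.
\]
\end{lemma}
\begin{proof}
Fix smooth probability densities $\phi_0,\phi_1$ on $\T$ with disjoint
supports, and a smooth function $\phi$ equal to $0$ on $\supp\phi_0$
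and to $1$ on $\supp\phi_1$. Put $Q(t)=\sum_{i=1}^M\phi(t_i)$. Let
$\nu_r$ be the average of the products
\[
\prod_{i\in I}\phi_1(t_i)\prod_{i\notin I}\phi_0(t_i)
\]
over all sets $I\subset\{1,\dots,M\}$ with $r$ elements. Then
\eqref{eigen} and the bound for $Q$ are clear. Moreover,
\[
\Delta(t)=\frac1{M(M-1)}\sum_{i\neq j}
(\phi_1-\phi_0)(t_i)\,(\phi_1-\phi_0)(t_j)\prod_{l\neq i,j}\phi_0(t_l).
\]
Let $\kappa=\sup_{l\neq0}|\hat\phi_0(l)|$, so that $\kappa<1$. Suppose
that $\bk\in\Z^M$ has $p$ non-zero entries. Since $\phi_1-\phi_0$ has
mean zero, only the terms with $\bk_i\bk_j\neq0$ contribute to
$\hat\Delta(\bk)$. Hence $\hat\Delta(\bk)=0$ if $p<2$, and otherwise
\[
|\hat\Delta(\bk)|\leq\frac{4p(p-1)\kappa^{p-2}}{M(M-1)}
\lesssim M^{-2}.\qedhere
\]
\end{proof}

\section{Multipliers near the boundary}\label{sec4}
This section contains the proof of Theorem \ref{means}. Recall that
$d=n+1$. We choose $N$ so large that
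\begin{equation}\label{N}
\frac n2\Big(1-\frac d{N+1}\Big)\geq\alpha.
\end{equation}
Throughout, $k$ is large and $m\in\cM(\Omega)$. All constants, and the
meaning of ``large'', are independent of $m$.

Put $\psi(s)=\rho(s)-2\rho(2s)$. This function is supported in
$(1/2,2)$, and $\int s^j\psi=(1-2^{-j})\int s^j\rho=0$ for $0\leq j<N$.
Hence
\begin{equation}\label{flat}
|\hat\psi(\tau)|\lesssim|\tau|^N.
\end{equation}
With $\delta=2^{-k}$ and $\tilde m(x,s)=m(x,\f(x)+s)$, we have
\begin{equation}\label{diff}
L_k(m)-L_{k+1}(m)=\iint\tilde m(x,\delta s)\theta(x)\psi(s)\,dx\,ds.
\end{equation}

The set $Z_0=\nabla\f(\supp\theta)$ is a compact subset of the open set
$\nabla\f(V)$. Let $Z_1$ and $Z_2$ be its closed neighbourhoods of
radii $r$ and $2r$, where $r>0$ is so small that
$Z_2\subset\nabla\f(V)$. Then $V'=(\nabla\f)^{-1}(Z_2)$ is a compact
subset of $V$.

\subsection{Rescaling of a dyadic shell}
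Let $w=k^{-n}2^{-k/2}$. This is the scale $2^{-k/2}$ of \cite{cnr},
slightly reduced so that the second derivatives become small rather
than just bounded. For $a\in V'$ consider the affine map
\[
\Lambda_a(X,Y)=\big(a+wX,\ \f(a)+w\nabla\f(a)\cdot X+\delta Y\big).
\]
In the variables $(X,Y)$ the graph of $\f$ becomes the graph of
\[
\f_a(X)=\delta^{-1}\big(\f(a+wX)-\f(a)-w\nabla\f(a)\cdot X\big),
\]
and
\begin{equation}\label{small}
|\f_a(X)|\lesssim w^2/\delta=k^{-2n},\qquad|X|\leq1.
\end{equation}
In particular $\Lambda_a$ maps $\{|X|\leq1\}\times[1/2,2]$ into
$\Omega$. Fix $\chi\in\Cc(\R^n)$, supported in the unit ball and with
$\int\chi=1$, and use $G(X,Y)=\chi(X)\psi(Y)$ as a window. We set
\[
H_a=\big((m\circ\Lambda_a)\,G\big)^{\wedge},\qquad a\in V'.
\]
By \eqref{sup}, each derivative of $H_a$ is bounded on $\R^d$,
uniformly in $a$, $k$ and $m$.

The substitution $s=Y-\f_a(X)$, together with \eqref{sup} and
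\eqref{small}, gives
\begin{align*}
H_a(0)&=\iint\tilde m(a+wX,\delta s)\chi(X)\psi(s+\f_a(X))\,dX\,ds\\
&=\iint\tilde m(a+wX,\delta s)\chi(X)\psi(s)\,dX\,ds+O(k^{-2n}).
\end{align*}
We multiply by $\theta(a)$ and integrate. Since
$\int\theta(x-wX)\chi(X)\,dX$ differs from $\theta(x)$ by $O(w)$ in
$L^1$, it follows from \eqref{diff} that
\[
L_k(m)-L_{k+1}(m)=\int\theta(a)H_a(0)\,da+O(k^{-2n}).
\]
In view of \eqref{nondeg} we may take $\zeta=\nabla\f(a)$ as a new
variable. Writing $a(\zeta)=(\nabla\f)^{-1}(\zeta)$, we are reduced to
proving
\begin{equation}\label{goal}
\int_{Z_0}|H_{a(\zeta)}(0)|\,d\zeta\lesssim k^{-\alpha}.
\end{equation}

\subsection{Estimate of the coefficients}
We use the lines \eqref{lines} with
\[
K=\lfloor k/4\rfloor,\qquad\gamma=K^{-n/(2N+2)}.
\]
For large $k$ we have
$|(\delta/w)v_\omega|\leq\sqrt n\,k^n2^{-k/4}\leq r$. Fix
$\zeta\in Z_1$ and define
\[
a_\omega=a\big(\zeta-(\delta/w)v_\omega\big)\in V',\qquad
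h_\omega(x,y)=e^{2\pi ix\cdot b_\omega/w}\,
G\big(\Lambda_{a_\omega}^{-1}(x,y)\big).
\]
Then $h_\omega\in\Cc(\Omega)$. If $(\xi,\eta)$ are the variables dual to
$(x,y)$, then for every $u\in L^1(\R^d)$
\[
\big|(u\circ\Lambda_a^{-1})^{\wedge}(\xi,\eta)\big|
=w^n\delta\,\big|\hat u\big(w(\xi+\eta\nabla\f(a)),\delta\eta\big)\big|.
\]
Introduce the variables $\Xi=w(\xi+\eta\zeta)$ and $\tau=\delta\eta$,
for which $d\Xi\,d\tau=w^n\delta\,d\xi\,d\eta$. Since
$w(\xi+\eta\nabla\f(a_\omega))-b_\omega=\Xi-P_\omega(\tau)$, we find
\begin{align*}
|\hat h_\omega(\xi,\eta)|
&=w^n\delta\,|\hat\chi(\Xi-P_\omega(\tau))|\,|\hat\psi(\tau)|,\\
|\widehat{mh_\omega}(\xi,\eta)|
&=w^n\delta\,|H_{a_\omega}(\Xi-P_\omega(\tau),\tau)|.
\end{align*}

Apply \eqref{mult} to $h=\sum\varepsilon_\omega h_\omega$, where the
$\varepsilon_\omega$ are independent random signs, and take
expectations. For complex numbers $s_\omega$ one has
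\[
\max_\omega|s_\omega|\leq
\mathbb E\Big|\sum\varepsilon_\omega s_\omega\Big|
\leq\Big(\sum|s_\omega|^2\Big)^{1/2}.
\]
Therefore
\begin{multline}\label{signs}
\iint\max_\omega|H_{a_\omega}(\Xi-P_\omega(\tau),\tau)|\,d\Xi\,d\tau\\
\leq\iint\Big(\sum_\omega|\hat\chi(\Xi-P_\omega(\tau))|^2\Big)^{1/2}
|\hat\psi(\tau)|\,d\Xi\,d\tau.
\end{multline}
By Lemma \ref{nikodym} (i), the sets
\[
\{(\Xi,\tau):\ 0\leq\tau\leq\gamma,\ \Xi-P_\omega(\tau)\in[0,\gamma)^n\},
\qquad\omega\in\cW,
\]
are pairwise disjoint. So the left-hand side of \eqref{signs} is at
least $\sum_\omega\int_{[0,\gamma]^d}|H_{a_\omega}|$. On the right-hand
side, the region $|\tau|\leq4\gamma$ contributes
$O(2^{nK}\gamma^{N+1})$, by \eqref{flat} and the triangle inequality.
The region $|\tau|\geq4\gamma$ contributes $O(2^{nK}K^{-n/2})$, by Lemma
\ref{nikodym} (ii) and the rapid decay of $\hat\psi$. As
$\gamma^{N+1}=K^{-n/2}$, we have shown that
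\begin{equation}\label{boxes}
2^{-nK}\sum_\omega\int_{[0,\gamma]^d}|H_{a_\omega}|\lesssim\gamma^{N+1}.
\end{equation}

By scaling and the equivalence of norms in finite dimension, every
polynomial $\pi$ of degree less than $N$ satisfies
$|\pi(0)|\lesssim\gamma^{-d}\int_{[0,\gamma]^d}|\pi|$. We apply this to
the Taylor polynomial of $H_a$ at the origin, and obtain
\[
|H_a(0)|\lesssim\gamma^{-d}\int_{[0,\gamma]^d}|H_a|+\gamma^N.
\]
Combining this with \eqref{boxes} and \eqref{N}, we arrive at
\[
2^{-nK}\sum_\omega\big|H_{a(\zeta-(\delta/w)v_\omega)}(0)\big|
\lesssim\gamma^{N+1-d}\lesssim k^{-\alpha},\qquad\zeta\in Z_1.
\]
Now integrate over $\zeta\in Z_1$. For every $\omega$ the set
$Z_1-(\delta/w)v_\omega$ contains $Z_0$, so \eqref{goal} follows.
Theorem \ref{means} is proved.

\section{Oscillations at separated scales}\label{sec5}
We first show how to pass from a series of products to a single
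function. No regularity of $E$ is needed for this step.

\begin{proposition}\label{merge}
Let $E\subset\R^d$ be closed, $d\geq2$. For $j\geq1$, let
$h_j\in\Cc(\R^d\setminus E)$ and let $U_j\neq0$ satisfy
$\hat U_j\in\Cc(\R^d)$. Suppose that
\[
\sum_{j\geq1}\|h_j\|_{\FL^1}\|U_j\|_{\FL^\infty}<\infty,
\]
and put $D_J=\sum_{j\leq J}h_jU_j$. Assume that there is an infinite
set $\cJ$ of positive integers such that
\begin{itemize}
\item[(a)] $\int D_J=1$ for every $J\in\cJ$;
\item[(b)] each compact subset of $\R^d\setminus E$ meets $\supp D_J$
for only finitely many $J\in\cJ$.
\end{itemize}
Then there are $f_j\in I_0(E)$, with $\sum\|f_j\|_{\FL^1}<\infty$, such
that $f=\sum f_j$ satisfies
\[
\inf_{g\in I_0(E)}\|f-fg\|_{\FL^1}>0.
\]
\end{proposition}

The proof occupies the next three subsections.

\subsection{Choice of the scales}
Number the pairs $(j,l)$, $j\geq1$, $l\geq0$, as $p=1,2,\dots$, in order
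of increasing $j+l$. Then $(j,l)$ comes before $(j,l+1)$, and the
number of $(j,l)$ is at least $j$. To the pair $(j,l)$, with number
$p$, we attach the functions given by Lemma \ref{levels} for
$M=M_l=\lceil2^{2l/3}\rceil+1$. We call them
$Q^{(p)},\nu_r^{(p)},\Delta^{(p)}$. Observe that
\begin{equation}\label{twosums}
\sum_{l\geq0}2^{-l}M_l<\infty,\qquad\sum_{l\geq0}2^lM_l^{-2}<\infty,
\end{equation}
and that $\|\nu_r^{(p)}\|_{\Fl^\infty}=1$. Put $\beta_0=1$ and
\[
\beta_p=\prod_{p'\leq p}
\max\big(\|\nu_0^{(p')}\|_{\Fl^1},\|\nu_1^{(p')}\|_{\Fl^1}\big).
\]
This sequence is non-decreasing. It does not depend on the dilations
that will be chosen below, and this is what makes the choice possible.

Select $J_1<J_2<\cdots$ in $\cJ$ so that
\[
\beta_p\sum_{j>J_p}\|h_j\|_{\FL^1}\|U_j\|_{\FL^\infty}\leq2^{-p}/12.
\]
Let $p(j)$ be the number of indices $p$ with $J_p<j$. Then $p(j)<j$, and
$j\leq J_p$ whenever $p>p(j)$. Replacing $(h_j,U_j)$ by
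$(t_jh_j,t_j^{-1}U_j)$ for suitable $t_j>0$, which changes neither the
products nor the hypotheses, we may assume that
\begin{equation}\label{normal}
\beta_{p(j)}\|U_j\|_{\FL^\infty}=1,\qquad\text{and consequently}\qquad
\sum_{j>J_1}\|h_j\|_{\FL^1}\leq\frac1{12}.
\end{equation}

We now choose $\lambda_1,\lambda_2,\dots$ inductively. For a function
$F$ attached to the index $p$ we write $\tilde F=F^{[\lambda_p]}$. We
also put
\[
\mu^0=1,\qquad\mu^p=\tilde\nu_1^{(1)}\cdots\tilde\nu_1^{(p)}.
\]
Call $(F_1,\dots,F_p)$ a \emph{string} if each $F_{p'}$ is one of
$\nu_0^{(p')},\nu_1^{(p')},\Delta^{(p')}$. By Lemma \ref{separation} we
can take $\lambda_p$ so large that
\begin{equation}\label{choice1}
\|U_j\tilde F_1\cdots\tilde F_p\|_{\FL^\infty}\leq(1+2^{-p})
\|F_p\|_{\Fl^\infty}\|U_j\tilde F_1\cdots\tilde F_{p-1}\|_{\FL^\infty}
\end{equation}
for all $j\leq J_p$ and all strings, and also
\begin{equation}\label{choice2}
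\Big|\int D_{J_1}(\mu^p-\mu^{p-1})\Big|\leq2^{-p}/4.
\end{equation}
At each step these are finitely many conditions.

Fix $j$, and consider a string with $F_{p'}\neq\Delta^{(p')}$ for all
$p'<j$. We estimate the factors with $p'\leq p(j)$ by \eqref{crude} and
the others by \eqref{choice1}. Using \eqref{normal} and
$\prod(1+2^{-p})<3$, we get
\begin{equation}\label{string}
\|U_j\tilde F_1\cdots\tilde F_p\|_{\FL^\infty}
\leq3\prod_{p'\leq p}\|F_{p'}\|_{\Fl^\infty}.
\end{equation}
In particular,
\begin{equation}\label{Umu}
\|U_j\mu^p\|_{\FL^\infty}\leq3,\qquad\forall j,p.
\end{equation}

\subsection{The identities at a finite stage}
Write $Q^{j,l},\nu_r^{j,l},\Delta^{j,l}$ for the dilated functions on
$\R^d$ attached to the pair $(j,l)$. Fix $j$ and $p$. The pairs $(j,l)$
with number at most $p$ are those with $l<r$, for some integer
$r=r_j(p)\geq0$, and $r_j(p)\to\infty$ as $p\to\infty$. With empty
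products equal to $1$, define
\begin{align*}
A_l&=\prod_{i<l}\nu_1^{j,i}\prod_{l\leq i<r}\nu_0^{j,i}
&&(0\leq l\leq r),\\
B_l&=\Big(\prod_{i<l}\nu_1^{j,i}\Big)\,\nu_2^{j,l}
\prod_{l<i<r}\nu_0^{j,i}&&(0\leq l<r),
\end{align*}
and
\[
\mu_j^p=A_r,\qquad q_j^p=1-\sum_{l<r}2^{-l-1}Q^{j,l},\qquad
W_j^p=2^rA_r-\sum_{l<r}2^lB_l.
\]
Then $\mu^p=\prod_j\mu_j^p$. By \eqref{eigen},
\[
q_j^pA_r=2^{-r}A_r,\qquad
q_j^pB_l=\big(2^{-l}-2\cdot2^{-l-1}\big)B_l=0,
\]
and therefore
\begin{equation}\label{ident}
q_j^p\mu_j^p=2^{-r_j(p)}\mu_j^p,\qquad q_j^pW_j^p=\mu_j^p.
\end{equation}
On the other hand, a telescoping sum gives
\begin{align}
W_j^p&=A_0-\sum_{l<r}2^l(A_l-2A_{l+1}+B_l)\nonumber\\
&=A_0-\sum_{l<r}2^l\Big(\prod_{i<l}\nu_1^{j,i}\Big)\,\Delta^{j,l}
\prod_{l<i<r}\nu_0^{j,i}.\label{telescope}
\end{align}

Now set
\[
T_j^p=U_jW_j^p\prod_{i\neq j}\mu_i^p.
\]
If we insert \eqref{telescope}, each term corresponds to a string. The
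only factor of type $\Delta$ which can occur in it is $\Delta^{j,l}$,
whose number is at least $j$. Hence \eqref{string} applies, and by
Lemma \ref{levels} and \eqref{twosums}
\begin{equation}\label{Tbound}
\|T_j^p\|_{\FL^\infty}\leq3\Big(1+C_0\sum_{l\geq0}2^lM_l^{-2}\Big)=:C_1.
\end{equation}
Moreover, \eqref{ident} yields
\begin{equation}\label{cross}
q_j^pT_j^p=U_j\mu^p,\qquad q_i^pT_j^p=2^{-r_i(p)}T_j^p\quad(i\neq j).
\end{equation}

\subsection{Passage to the limit}
By \eqref{crude} and \eqref{twosums}, multiplication by $q_j^p$
converges, in the operator norm on $\FL^1$, to multiplication by
\[
q_j=1-\sum_{l\geq0}2^{-l-1}Q^{j,l},
\]
and the norm of the limit is bounded independently of $j$. By
\eqref{Tbound} and a diagonal argument, there is a subsequence of
indices $p$ along which, for every $j$, $T_j^p$ converges weak$^*$ in
$\FL^\infty$ to some $T_j$ with $\|T_j\|_{\FL^\infty}\leq C_1$. All
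limits in $p$ will be taken along this subsequence. From \eqref{cross}
we obtain, for $v\in\FL^1$,
\begin{equation}\label{limit}
\langle T_j,q_jv\rangle=\lim_p\int U_j\mu^pv,\qquad
\langle T_j,q_iv\rangle=0\quad(i\neq j).
\end{equation}

To add the $T_j$ we use the second coordinate. The support of
$\hat U_j$ lies in a strip $|\xi_2|\leq R_j$. Since $T_j^p$ is $U_j$
times a function of $z_1$, the Fourier transforms of $T_j^p$ and $T_j$
are supported in the same strip. Choose characters
$e_j(z)=e^{2\pi is_jz_2}$ so that the strips $|\xi_2+s_j|\leq R_j$ are
pairwise disjoint. Then the series
\[
T=\sum_{j\geq1}\overline{e_j}\,T_j
\]
converges weak$^*$, and $\|T\|_{\FL^\infty}\leq C_1$. Put
\[
f_j=e_jq_jh_j\in I_0(E),\qquad f=\sum_{j\geq1}f_j.
\]
By \eqref{normal}, $\sum\|f_j\|_{\FL^1}<\infty$.

Let $g\in\FL^1$ or $g=1$. We expand first $f$ and then $T$, and use
\eqref{limit}. The result is the convergent series
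\begin{equation}\label{pairing}
\langle T,fg\rangle=\sum_{j\geq1}\lim_p\int h_jU_j\,g\,\mu^p.
\end{equation}
Its $J$-th partial sum is $\lim_p\int D_Jg\mu^p$. If $g\in I_0(E)$,
this vanishes for all large $J\in\cJ$, by (b). Hence
\[
\langle T,fg\rangle=0,\qquad\forall g\in I_0(E).
\]
If $g=1$, the partial sum of index $J_1$ differs from $1$ by at most
$1/4$, by (a) and \eqref{choice2}. By \eqref{Umu} and \eqref{normal},
the remaining terms have a sum of modulus at most $1/4$. Thus
$|\langle T,f\rangle|\geq1/2$, and
\[
\|f-fg\|_{\FL^1}\geq\frac{|\langle T,f-fg\rangle|}{C_1}
\geq\frac1{2C_1},\qquad\forall g\in I_0(E).
\]
This proves Proposition \ref{merge}.

\subsection{Proof of Theorem \ref{main}}
The hypothesis implies $d\geq4$. Suppose first that $d=4$, so that
$n=3$. After shrinking $V$ we may assume \eqref{nondeg}. By
\eqref{graph}, the set $\Omega$ in \eqref{omega} is disjoint from $E$.
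We apply Theorem \ref{means} with $\alpha=5/4$, choosing $\theta$ and
$\rho$ with integral $1$. Such a $\rho$ exists because the monomials
are linearly independent on $(1,2)$.

For large $k$, the function $\theta(x)\,2^k\rho(2^k(y-\f(x)))$ is
continuous, has integral $1$, and has compact support in the open set
\[
\Omega_k=\{(x,y):\ x\in V,\ 2^{-k}<y-\f(x)<2^{1-k}\}\subset\Omega.
\]
Its integral against $m$ is $L_k(m)$. Mollifying it and using
\eqref{sup}, we obtain $S_k\in\Cc(\Omega_k)$ with $\int S_k=1$ and
\[
\Big|\int mS_k-L_k(m)\Big|\leq2^{-k},\qquad\forall m\in\cM(\Omega).
\]
Hence, for some $k_1$,
\[
\sup_{m\in\cM(\Omega)}\Big|\int m(S_{k+1}-S_k)\Big|\lesssim k^{-5/4},
\qquad k\geq k_1.
\]
By Lemma \ref{duality}, each of the non-zero functions
\[
S_{k_1},\qquad S_{k_1+1}-S_{k_1},\qquad S_{k_1+2}-S_{k_1+1},\qquad\dots
\]
is a finite sum of products $hU$, and the sum of
$\|h\|_{\FL^1}\|U\|_{\FL^\infty}$ over all these products is finite. We
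list the non-zero products in this order as $h_jU_j$. Then every $S_k$,
$k\geq k_1$, is one of the partial sums $D_J$; let $\cJ$ be the set of
the corresponding indices. Condition (a) of Proposition \ref{merge}
holds. So does (b), because each point of $\Omega_k$ is within
$2^{1-k}$ of $E$. The proposition gives the required function, after
multiplication by a constant.

Now let $d>4$. After a translation and a rotation of the variable $x$,
we may assume that $0\in V$ and that the upper left $3\times3$ block of
$\f''(0)$ is invertible. Let $\Pi\cong\R^4$ be the subspace
$x_4=\dots=x_{d-1}=0$. The previous case applies to $E\cap\Pi$. It
gives $f=\sum f_j$, with $f_j\in I_0(E\cap\Pi)$ and
$\sum\|f_j\|_{\FL^1(\Pi)}<\infty$, such that
$\|f-fg\|_{\FL^1(\Pi)}\geq1$ for all $g\in I_0(E\cap\Pi)$. Take
$\phi\in\Cc(\R^{d-4})$ with $\phi(0)=1$, and let $\epsilon_j>0$ be so
small that $f_j\otimes\phi(\cdot/\epsilon_j)$ has support disjoint from
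$E$. The series
\[
f^\sharp=\sum_jf_j\otimes\phi(\cdot/\epsilon_j)
\]
converges absolutely in $\FL^1(\R^d)$, and $f^\sharp|_\Pi=f$. If
$g\in I_0(E)$, then $g|_\Pi\in I_0(E\cap\Pi)$, and therefore
\[
\|f^\sharp-f^\sharp g\|_{\FL^1(\R^d)}
\geq\|f-f\,g|_\Pi\|_{\FL^1(\Pi)}\geq1.
\]
The proof of Theorem \ref{main} is complete.

\subsection{Proof of Corollary \ref{ball}}
Take a point of $\overline O$ at maximal distance from the origin. It
lies on $\partial O$, and there the second fundamental form is
definite, hence of rank $d-1\geq3$. If the $y$-axis is the outer
normal, \eqref{graph} holds for $E=\overline O$. If it is the inner
normal, \eqref{graph} holds for $E=\R^d\setminus O$. In both cases
Theorem \ref{main} applies.

\section{Scope of the results}\label{sec6}
\subsection{Flat boundaries}
Curvature cannot be dispensed with in Theorem \ref{main}, since
half-spaces are Ditkin sets. The same is true of Theorem \ref{means}.
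Let $\f=0$, let $\rho\neq0$ be real and let $\int\theta=1$. For large
$k$ the function
\[
m_k(x,y)=\rho(2^ky)/\|\rho\|_{\FL^1(\R)}
\]
belongs to $\cM(\Omega)$. We have $L_{k+1}(m_k)=0$, whereas $L_k(m_k)$
is a positive constant independent of $k$. So there is no decay at all
in \eqref{meansest}.

\subsection{Dimensions two and three}
Theorem \ref{means} also applies when $n=1,2$. Assume that $\f$ is
smooth and satisfies \eqref{nondeg}, and take $\rho$ and $\theta$ as
above, with $\rho$ satisfying the moment conditions. The computation
just made shows that the norm of multiplication by
$\rho(2^k(y-\f(x)))$, on the functions in $\Cc(\Omega)$ with the
$\FL^1$ norm, is at least $ck^\alpha$ for large $k$, where
$0<\alpha<n/2$. Thus the dyadic cut-offs, which are uniformly bounded
for a half-space, are already unbounded for the disc.\par
However, for $n\leq2$ the series $\sum k^{-\alpha}$ diverges, and our
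argument does not provide the input of Proposition \ref{merge}. We do
not know whether the closed disc in $\R^2$, or the closed ball in
$\R^3$, is a Ditkin set. Proposition \ref{merge} and Lemma
\ref{duality} are valid in these dimensions as well. To obtain a
negative answer it would therefore suffice to show that, for some
$\theta$ and $\rho$ of integral $1$, the means $L_k(m)$ converge
uniformly on $\cM(\Omega)$ along a subsequence of indices $k$.

\end{document}
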